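# Almost-polynomial hardness of sparse principal component analysis and the 2→4 norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, under the Exponential Time Hypothesis (ETH), no polynomial-time algorithm approximates Sparse Principal Component Analysis in $N$ variables within a factor $N^{1/(\log\log N)^c}$, where $c$ is an absolute constant. Under Gap-ETH, every factor $N^{o(1)}$ is excluded. This holds for the cardinality constrained problem, for its $\ell_1$ formulation as a norm constrained quadratic problem, and for their nonnegative variants. We obtain these results by proving the same hardness for the $2\to4$ norm of a matrix, for which the known ETH bound was $\exp((\log N)^{1/2-\epsilon})$. The proof rests on a weighted form of Gaussian hypercontractivity, whose best constant is determined, up to lower order terms, by a minimization over translations of the Gaussian. The hardness extends to the cubic trust-region subproblem, the spectral norm of third-order tensors and the best separable state problem.

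## 1 Introduction

Directions of large variance that involve only a few variables are sought throughout statistics and machine learning. A standard way to find them, due to Jolliffe, Trendafilov and Uddin [14], is to solve

$$
\begin{array}{ll}\text{maximize} & x^T\Sigma x\\ \text{subject to} & \|x\|_2\le 1\\ & \|x\|_1\le\gamma\end{array}\tag{P}
$$

where $\Sigma\in\mathbb S^N$ is a positive semidefinite covariance matrix and $\gamma\ge1$ controls the sparsity. We write (P$_0$) for the version in which the last constraint is replaced by $\|x\|_0\le k$. Both are known as Sparse Principal Component Analysis (Sparse PCA).

Without its last constraint, (P) is an eigenproblem. The same is true, more generally, of the Trust-Region Subproblem (TRS) of optimizing a quadratic function over a ball [2]. Rontsis, Goulart and Nakatsukasa [23] exploit this in an active-set method for quadratic problems with a norm constraint and linear inequalities, with (P) and its nonnegative variant as their largest application. Since such problems are NP-hard, their method aims only at first-order critical points. It is natural to ask what is lost by this: how close to the global optimum can any efficient method be guaranteed to get?

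The known answers are far apart. Problem (P$_0$) is NP-hard [18]. Chan, Papailiopoulos and Rubinstein [7] gave an $N^{1/3}$-approximation, proved NP-hardness within some factor $1+\epsilon$, and excluded every constant factor under the Small-Set Expansion Hypothesis. Sparse PCA is also tied, by an elementary argument that we recall in §4.1, to the matrix norm

$$\|B\|_{2\to4}:=\max_{\|y\|_2\le1}\|By\|_4 .$$

Barak, Brandão, Harrow, Kelner, Steurer and Zhou [3], building on [1, 12], showed that under ETH this norm cannot be approximated in polynomial time within $\exp((\log N)^{1/2-\epsilon})$. To our knowledge, this is the largest factor excluded for either problem under a standard worst-case hypothesis. The square root comes from their method. A formula of size $n$ is turned into a matrix of size about $2^{\sqrt n}$ with a constant gap, and at most about $\sqrt n$ tensor powers can be taken before the size reaches $2^n$.

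We remove this barrier. We prove that neither the $2\to4$ norm nor Sparse PCA can be approximated in polynomial time within

$$N^{1/(\log\log N)^c}\ \text{ under ETH},\qquad\text{or within any factor } N^{o(1)}\ \text{ under Gap-ETH}.$$

These are the factors that Manurangsi [19] obtained for Densest $k$-Subgraph, and we follow his choice of hypotheses. His result does not carry over directly, because shifting an adjacency matrix to make it positive semidefinite can destroy the gap.

Our reduction creates a gap that is exponential in $n$ in a single step. It starts from Nelson's inequality [21], a $2\to4$ bound on Gaussian space whose extremal functions are indexed by the vectors $y\in\mathbb R^n$. We insert a weight that penalizes those $y$ which do not encode a satisfying assignment. The main difficulty is to show that no other function can escape the penalty. We do this by running the semigroup argument of Gross [11] with a moving weight, and applying a stability estimate of Eldan, Lehec and Shenfeld [10] along the way. Satisfying assignments are encoded by short vectors $y$, so polynomials of low degree suffice and the resulting matrix has subexponential size.

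Section 2 contains the weighted inequality. Section 3 gives the reduction and the hardness of the $2\to4$ norm (Theorem 3). Section 4 derives the hardness of Sparse PCA (Theorem 4) and of the related problems.

**Notation used:** $\mathbb S^N$ is the set of real symmetric $N\times N$ matrices, $\|x\|_0$ counts the nonzero entries of $x$, and $\log$ is to base two. The standard Gaussian measure on $\mathbb R^n$ is $\mu$, the vector $G$ has law $\mu$, and $L^p:=L^p(\mu)$. An algorithm *approximates* a value $v\ge0$ *within* $g$ if it returns a number in $[v/g,v]$. In particular, it does so if it returns a feasible point of objective value at least $v/g$. Algorithms are deterministic and their inputs are rational.

## 2 A weighted hypercontractive inequality

This section determines how the best constant in Nelson's inequality responds to a weight. The proof of its main result is given separately in §2.A.

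The Ornstein–Uhlenbeck semigroup is

$$T_\tau f(x):=\mathbb E f\big(e^{-\tau}x+\sqrt{1-e^{-2\tau}}\,G\big),$$

and its generator is $\mathcal L:=\Delta-x^T\nabla$. We set $\tau_1:=\frac12\ln3$ and $T:=T_{\tau_1}$. The orthonormal Hermite polynomials $h_\alpha$, $\alpha\in\mathbb N^n$, satisfy $Th_\alpha=3^{-|\alpha|/2}h_\alpha$. Nelson's inequality [21] states that

$$\|Tf\|_{L^4}\le\|f\|_{L^2}\qquad\text{for all } f\in L^2.\tag{1}$$

Equality holds for the exponentials (see [6])

$$f_y(x):=\exp\big(\tfrac12y^Tx-\tfrac14\|y\|_2^2\big),\qquad y\in\mathbb R^n .$$

Indeed, a Gaussian integral gives $\|f_y\|_{L^2}=\|Tf_y\|_{L^4}=1$. Note also that $f_y^2\,d\mu$ is the law of $y+G$.

We call a function *regular* if it is smooth, bounded, and has bounded derivatives of all orders. For a Lipschitz function $\varphi$ on $\mathbb R^n$ we define

$$\bar\varphi(y):=\mathbb E\varphi(y+G),\qquad \varphi_*:=\inf_{y\in\mathbb R^n}\bar\varphi(y).$$

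We wish to compare $\|Tf\|_{L^4}$ with the weighted norm $\|e^\Lambda f\|_{L^2}$. For the exponentials this is immediate.

**Proposition 1.** *If $\Lambda$ is $\ell$-Lipschitz, then $\|e^\Lambda f_y\|_{L^2}\le\exp(\bar\Lambda(y)+\ell^2)$ for every $y$.*

*Proof.* We have $\|e^\Lambda f_y\|_{L^2}^2=\mathbb E e^{2\Lambda(y+G)}$. Now apply the Gaussian concentration bound $\mathbb Ee^{\lambda\varphi(G)}\le e^{\lambda\mathbb E\varphi(G)+\lambda^2\ell^2/2}$, valid for $\ell$-Lipschitz $\varphi$ [16], with $\lambda=2$. ∎

The best constant in the weighted inequality is therefore at least $\exp(-\Lambda_*-\ell^2)$. The following theorem shows that arbitrary functions do little better.

**Theorem 1.** *Let $\Lambda:\mathbb R^n\to\mathbb R$ be regular and $\ell$-Lipschitz. Then, for every $f\in L^2$,*

$$\|Tf\|_{L^4}\le\exp\big(-\Lambda_*+\ell^2+4\ell^{4/3}n^{1/3}\big)\,\|e^\Lambda f\|_{L^2}.$$

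*Proof.* See §2.A. ∎

To read this bound, let $\Lambda$ be $s$ times a sum of $n$ bounded local terms. Then $\Lambda_*$ can be of order $sn$, while $\ell=O(s\sqrt n)$ and the error is $O(s^{4/3}n)$. The error is of lower order for small $s$, uniformly in the dimension.

### 2.A Proof of Theorem 1

Let $\nu$ be a probability measure with density $F$ with respect to $\mu$, where $\ln F$ is regular. Its relative entropy, Fisher information and *deficit* are

$$\operatorname{Ent}(\nu):=\mathbb E_\nu\ln F,\qquad I(\nu):=\mathbb E_\nu\|\nabla\ln F\|_2^2,\qquad \delta(\nu):=\tfrac12I(\nu)-\operatorname{Ent}(\nu).$$

Eldan, Lehec and Shenfeld [10] showed that a measure with a small deficit is close to a mixture of translates of $\mu$. We need only a weak form of their result, and we include the argument for completeness.

**Lemma 1.** *We have $\delta(\nu)\ge0$, and every $\ell$-Lipschitz function $\varphi$ satisfies*

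$$\mathbb E_\nu\varphi\ge\varphi_*-3\ell\,(n\,\delta(\nu))^{1/4}.$$

*Proof.* Let $W_t$ be a standard Brownian motion in $\mathbb R^n$, and let $F_t(x):=\mathbb EF(x+\sqrt{1-t}\,G)$. The Föllmer process is the solution of

$$X_0=0,\qquad dX_t=dW_t+v_t\,dt,\qquad v_t:=\nabla\ln F_t(X_t),\qquad 0\le t\le1 .$$

We use three standard facts about it [17, 10]: $X_1$ has law $\nu$, the drift $v_t$ is a martingale, and $\operatorname{Ent}(\nu)=\frac12\int_0^1\mathbb E\|v_t\|_2^2\,dt$. Since $I(\nu)=\mathbb E\|v_1\|_2^2$, orthogonality of martingale increments gives, for every $u\in(0,1]$,

$$\delta:=\delta(\nu)=\frac12\int_0^1\mathbb E\|v_1-v_t\|_2^2\,dt\ \ge\ \frac u2\,\mathbb E\|v_1-v_u\|_2^2 .$$

Write $X_1=Y+(W_1-W_u)+R$, where

$$Y:=X_u+(1-u)v_u,\qquad R:=\int_u^1(v_t-v_u)\,dt .$$

Then $\mathbb E\|R\|_2^2\le\mathbb E\|v_1-v_u\|_2^2\le2\delta/u$, and $R=0$ when $u=1$.

Let $G$ be independent of $W$. Given $Y$, the vector $(W_1-W_u)+\sqrt u\,G$ has law $\mu$. Hence

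$$\mathbb E_\nu\varphi\ \ge\ \mathbb E\bar\varphi(Y)-\ell\big(\mathbb E\|R\|_2+\sqrt{un}\big)\ \ge\ \varphi_*-\ell\big(\mathbb E\|R\|_2+\sqrt{un}\big).$$

Take $u=1$ if $2\delta\ge n$, take $u=\sqrt{2\delta/n}$ if $0<2\delta<n$, and let $u\to0$ if $\delta=0$. In each case the error is at most $2\ell(2\delta n)^{1/4}\le3\ell(\delta n)^{1/4}$. ∎

We next repeat the calculation of Gross [11] in the presence of a weight. Let $f>0$ with $\ln f$ regular. For $0\le\tau\le\tau_1$ define

$$q(\tau):=1+e^{2\tau},\qquad \zeta(\tau):=\int_0^\tau\Big(1-\frac2{q(u)}\Big)du,\qquad \psi_\tau:=\Big(1-\frac\tau{\tau_1}\Big)T_{\zeta(\tau)}\Lambda ,$$

and

$$g_\tau:=\ln T_\tau f+\psi_\tau,\qquad \Phi(\tau):=\ln\|e^{g_\tau}\|_{L^{q(\tau)}},\qquad d\nu_\tau:=e^{q(\tau)(g_\tau-\Phi(\tau))}\,d\mu .$$

Thus $q$ increases from $2$ to $4$, each $\nu_\tau$ is a probability measure with a regular log-density, and

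$$\Phi(0)=\ln\|e^\Lambda f\|_{L^2},\qquad\Phi(\tau_1)=\ln\|Tf\|_{L^4}.\tag{2}$$

**Lemma 2.** *For $0<\tau<\tau_1$,*

$$\Phi'(\tau)=-\frac{2(q-1)}{q^2}\,\delta(\nu_\tau)-\frac1{\tau_1}\mathbb E_{\nu_\tau}T_{\zeta}\Lambda+\mathbb E_{\nu_\tau}\|\nabla\psi_\tau\|_2^2 .$$

*Proof.* We omit the argument $\tau$. All spatial derivatives of $g$ and $\psi$ are bounded, and their time derivatives grow at most linearly in $x$. This justifies differentiating under the integral and integrating by parts. Since $q'=2(q-1)$,

$$\Phi'=\frac{q'}{q}\,(\mathbb E_\nu g-\Phi)+\mathbb E_\nu\partial_\tau g=\frac{2(q-1)}{q^2}\operatorname{Ent}(\nu)+\mathbb E_\nu\partial_\tau g .$$

The function $g-\psi$ equals $\ln T_\tau f$, so

$$\partial_\tau g=\mathcal L(g-\psi)+\|\nabla g-\nabla\psi\|_2^2+\partial_\tau\psi .$$

Integration by parts gives $\mathbb E_\nu\mathcal L\varphi=-q\,\mathbb E_\nu\nabla g^T\nabla\varphi$ for regular $\varphi$. We use this with $\varphi=g$ and with $\varphi=\psi$. As $I(\nu)=q^2\,\mathbb E_\nu\|\nabla g\|_2^2$, we obtain

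$$\mathbb E_\nu\partial_\tau g=-\frac{q-1}{q^2}I(\nu)+\mathbb E_\nu\Big[\partial_\tau\psi-\Big(1-\frac2q\Big)\mathcal L\psi+\|\nabla\psi\|_2^2\Big].$$

Finally, $\zeta$ was chosen so that $\partial_\tau\psi-(1-2/q)\mathcal L\psi=-T_\zeta\Lambda/\tau_1$. ∎

We can now prove Theorem 1. The functions $T_\zeta\Lambda$ and $\psi_\tau$ are $\ell$-Lipschitz. Moreover,

$$\mathbb E\,T_\zeta\Lambda(y+G)=\bar\Lambda(e^{-\zeta}y),$$

so $(T_\zeta\Lambda)_*=\Lambda_*$. For $q\in[2,4]$ we have $2\tau_1(q-1)/q^2\ge3\tau_1/8\ge1/5$. Lemmas 1 and 2 therefore give

$$\tau_1\Phi'(\tau)\le-\Lambda_*+\ell^2+\sup_{\delta\ge0}\Big(3\ell(n\delta)^{1/4}-\frac\delta5\Big)\le-\Lambda_*+\ell^2+4\ell^{4/3}n^{1/3}.$$

Integrating over $[0,\tau_1]$ and using (2) proves the theorem when $\ln f$ is regular.

Such functions are dense among the nonnegative functions of $L^2$. Both sides of the inequality are continuous on $L^2$, by (1) and the boundedness of $\Lambda$, so it holds for all $f\ge0$. The general case follows from $|Tf|\le T|f|$. ∎

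## 3 A reduction from 3-SAT to the 2→4 norm

A *$(D,\epsilon)$-formula* is a CNF formula with the following properties. Each clause has at most three literals, on distinct variables. Each variable occurs in at least one and at most $D$ clauses. Either the formula is satisfiable, or every assignment violates at least an $\epsilon$ fraction of the clauses.

With $n$ variables and $m$ clauses we have $n/3\le m\le Dn$. Throughout this section $D$ and $\epsilon$ are fixed, and implied constants depend only on them.

**Theorem 2.** *There is a constant $\eta_0>0$ with the following property. Suppose that we are given a $(D,\epsilon)$-formula on $n$ variables and a number $\eta\le\eta_0$ such that $1/\eta$ is a positive integer and $\eta^{28}n\ge1$. Put*

$$N:=2^{\lceil\eta n\rceil},\qquad\theta:=\tfrac1{16}e^{-\eta^{28}n}.$$

*Then Algorithm 1 computes, in time $N^{O(1)}$, a rational $N\times N$ matrix $B$ such that*

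1. *$\|B\|_{2\to4}\ge\theta$ if the formula is satisfiable;*
2. *$\|B\|_{2\to4}<\theta N^{-\eta^{27}}$ otherwise.*

---

**Algorithm 1:** Construction of $B$

1. Form the weight $\Lambda$ of (3), and set $d:=\lceil\eta^2n\rceil$.
2. Compute a cubature rule for $\mu$ that is exact up to degree $4d$.
3. Form the matrices $Q$ and $V$ of (5).
4. **Return** a rational approximation of $VQ^{-1/2}$ with Frobenius error at most $e^{-n}$, padded with zeros to size $N\times N$.

---

Subsections 3.1–3.4 describe these steps and prove Theorem 2. Each claim made for "small $\eta$" holds once $\eta_0$ is chosen small enough.

### 3.1 Encode the formula in a weight

We identify true with $+1$ and false with $-1$. For a variable $i$ of a clause $C$, let $\sigma_{C,i}\in\{\pm1\}$ be the value of that variable which satisfies $C$. Define

$$\Lambda(x):=\eta^{21}\sum_C\ \prod_{i\in C}\big(1-\sqrt e\,\cos(x_i-\sigma_{C,i}\eta)\big).\tag{3}$$

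This function is regular. Each factor is bounded by $3$ and has derivative bounded by $2$. Hence $|\Lambda|\le27D\eta^{21}n$, and $\Lambda$ is Lipschitz with constant $\ell:=18D\eta^{21}\sqrt n$. For small $\eta$,

$$|2\Lambda|\le\frac{\eta^2n}{100},\qquad\ell^2\le\eta^{28}n,\qquad\ell^{4/3}n^{1/3}=O(\eta^{28}n).\tag{4}$$

**Lemma 3.** *If $a\in\{\pm1\}^n$ satisfies the formula, then $\bar\Lambda(\eta a)=0$. If the formula is unsatisfiable, then $\Lambda_*\ge\epsilon\eta^{27}n/81$.*

*Proof.* We have $\mathbb E\cos(z+G_i)=e^{-1/2}\cos z$, and the variables of a clause are distinct. Therefore

$$\bar\Lambda(y)=\eta^{21}\sum_C\ \prod_{i\in C}\big(1-\cos(y_i-\sigma_{C,i}\eta)\big).$$

Every term is nonnegative. At $y=\eta a$, every term has a zero factor.

For the second claim, fix any $y$. Set $a_i=1$ if $\sin y_i\ge0$, and $a_i=-1$ otherwise. If $a$ violates $C$, then $\sigma_{C,i}\sin y_i\le0$ for all $i\in C$, and so

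$$\cos(y_i-\sigma_{C,i}\eta)=\cos y_i\cos\eta+\sigma_{C,i}\sin y_i\sin\eta\le\cos\eta\le1-\eta^2/3 .$$

The product for $C$ is then at least $\eta^6/27$. There are at least $\epsilon m\ge\epsilon n/3$ such clauses. ∎

### 3.2 Restrict to polynomials of low degree

Let $\mathcal P_d$ be the space of polynomials on $\mathbb R^n$ of degree at most $d=\lceil\eta^2n\rceil$, and define

$$\omega:=\max_{0\ne f\in\mathcal P_d}\frac{\|Tf\|_{L^4}}{\|e^\Lambda f\|_{L^2}} .$$

**Lemma 4.** *For small $\eta$, we have $\omega\ge\frac14e^{-\eta^{28}n}$ if the formula is satisfiable, and $\omega\le e^{-\epsilon\eta^{27}n/100}$ otherwise.*

*Proof.* The second claim follows from Theorem 1, Lemma 3 and (4).

For the first claim, let $a$ be a satisfying assignment and put $y:=\eta a$. The generating function of the Hermite polynomials gives

$$f_y=e^{-\lambda/2}\sum_\alpha\frac{(y/2)^\alpha}{\sqrt{\alpha!}}\,h_\alpha,\qquad\lambda:=\frac{\|y\|_2^2}4=\frac{\eta^2n}4 .$$

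The squared coefficients of total degree $j$ thus sum to $e^{-\lambda}\lambda^j/j!$. Let $f\in\mathcal P_d$ be the truncation of this series. The Chernoff bound for the Poisson distribution yields

$$\|f_y-f\|_{L^2}^2\le e^{(e-1)\lambda-d}\le e^{-\eta^2n/2}.$$

By (1), $\|Tf\|_{L^4}\ge1-e^{-\eta^2n/4}\ge\frac12$. By Proposition 1, Lemma 3 and (4),

$$\|e^\Lambda f\|_{L^2}\le e^{\ell^2}+e^{\sup\Lambda}\,e^{-\eta^2n/4}\le2e^{\eta^{28}n}.$$

Dividing these two bounds proves the claim. ∎

### 3.3 Replace the integrals by finite sums

For the numerator of $\omega$ we use the following effective form of Tchakaloff's theorem [24].

**Lemma 5.** *Let $n,r\ge1$ and $K:=\binom{n+r}r$. In time $K^{O(1)}$ one can compute at most $K$ points $x^j\in\mathbb Q^n$ and rational weights $p_j\ge0$ such that $\sum_jp_j\varphi(x^j)=\mathbb E\varphi(G)$ for every polynomial $\varphi$ of degree at most $r$.*

*Proof.* See the Appendix. ∎

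We apply Lemma 5 with $r=4d$. For the denominator we replace $e^{2\Lambda}$ by its Taylor polynomial

$$U:=\sum_{j=0}^d\frac{(2\Lambda)^j}{j!}.$$

Since $|2\Lambda|\le d/100$, the relative error is at most $e^{d/50}(e/100)^d\le\frac12$. Hence $\frac12e^{2\Lambda}\le U\le\frac32e^{2\Lambda}$.

For $|\alpha|,|\beta|\le d$ define

$$Q_{\alpha\beta}:=\mathbb E_\mu[U h_\alpha h_\beta],\qquad V_{j\alpha}:=p_j^{1/4}\,3^{-|\alpha|/2}\,h_\alpha(x^j).\tag{5}$$

The eigenvalues of $Q$ lie in $[\frac12e^{-d/100},\frac32e^{d/100}]$. For $f=\sum_\alpha c_\alpha h_\alpha\in\mathcal P_d$ we have $c^TQc=\mathbb E_\mu Uf^2$. We also have $\|Vc\|_4=\|Tf\|_{L^4}$, because $(Tf)^4$ has degree at most $4d$. Consequently

$$\omega/2\le\|VQ^{-1/2}\|_{2\to4}\le2\omega .$$

The $2\to4$ norm is at most the Frobenius norm and is unaffected by zero padding. The output of Algorithm 1 therefore satisfies

$$\omega/2-e^{-n}\le\|B\|_{2\to4}\le2\omega+e^{-n}.$$

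If the formula is satisfiable, Lemma 4 gives $\|B\|_{2\to4}\ge2\theta-e^{-n}\ge\theta$. Otherwise it gives

$$\|B\|_{2\to4}\le3e^{-\epsilon\eta^{27}n/100}<\tfrac1{16}e^{-3\eta^{28}n}\le\theta N^{-\eta^{27}}.$$

The middle inequality holds for $\eta\le\epsilon/700$ because $\eta^{28}n\ge1$. The last one holds because $\ln N\le2\eta n$.

### 3.4 Size and running time

The matrix $V$ has at most $\binom{n+4d}{4d}$ rows and $\binom{n+d}d$ columns. The weight $\Lambda$ is a linear combination of at most $27m$ functions $e^{\mathrm i\xi^Tx}$ with $\xi\in\mathbb Z^n$, so $U$ expands into at most $\binom{27m+d}d$ such terms. All three binomial coefficients are $\exp(O(\eta^2n\ln(1/\eta)))$, which is at most $N$ for small $\eta$. Also $n\le N$, since $\eta n\ge n^{27/28}$ and $n$ is large.

Each integral $\mathbb E_\mu[e^{\mathrm i\xi^Tx}h_\alpha h_\beta]$ is a product of one-dimensional integrals, and the $i$th of these is an explicit polynomial in $\xi_i$ multiplied by $e^{-\xi_i^2/2}$. Thus $Q$ and $V$ can be computed to $N^{O(1)}$ bits in time $N^{O(1)}$. The same is true of $VQ^{-1/2}$, by the bounds on the eigenvalues of $Q$. This completes the proof of Theorem 2. ∎

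### 3.5 Hardness of the 2→4 norm

We use two standard hypotheses about 3-SAT formulas with $m_0$ clauses.

* **ETH** [13]: for some $\kappa>0$, satisfiability cannot be decided in time $O(2^{\kappa m_0})$.
* **Gap-ETH** [9, 20]: for some $\kappa,\epsilon'>0$, satisfiable formulas cannot be distinguished in time $O(2^{\kappa m_0})$ from those in which every assignment violates an $\epsilon'$ fraction of the clauses.

We also use the quasi-linear PCP theorem [8, 4], together with the linear-size reduction to bounded occurrences of [22]. They provide constants $D,\epsilon,c_0$ and a polynomial-time reduction, preserving satisfiability and unsatisfiability, from 3-SAT to $(D,\epsilon)$-formulas with $n\le m_0(\log m_0)^{c_0}$ variables. By taking disjoint copies and increasing $c_0$, we may assume that $n\ge m_0$.

**Theorem 3.** *There is a constant $c$ such that the following hold for $N\times N$ matrices $B$.*

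1. *Under ETH, no polynomial-time algorithm approximates $\|B\|_{2\to4}$ within $N^{1/(\log\log N)^c}$.*
2. *Under Gap-ETH, no polynomial-time algorithm approximates $\|B\|_{2\to4}$ within a factor $N^{o(1)}$.*

*Proof.* In Theorem 2, an approximation within $N^{\eta^{27}/2}$ decides the formula.

For (1), apply the PCP reduction and take $1/\eta:=\lceil(\log m_0)^{c_0+1}\rceil$. For large $m_0$ the conditions of Theorem 2 hold, and

$$\sqrt{m_0}\le\log N=O(m_0/\log m_0).$$

The lower bound gives $\log\log N\ge\frac12\log m_0$. Hence $\eta^{27}/2\ge(\log\log N)^{-c}$ for $c:=27(c_0+1)+1$ and large $m_0$. An algorithm as in (1) would then decide 3-SAT in time $N^{O(1)}=2^{o(m_0)}$.

For (2), the reduction of [22] alone yields a $(D,\epsilon)$-formula with $n=\Theta(m_0)$, for suitable constants $D$ and $\epsilon$. Given a polynomial-time algorithm, choose a constant $\eta$ so small that the total running time $2^{O(\eta n)}$ is $O(2^{\kappa m_0})$. A factor $N^{o(1)}$ is smaller than $N^{\eta^{27}/2}$ for all large $N$, which contradicts Gap-ETH. ∎

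## 4 Applications

We say that a problem is *almost-polynomially hard* if both statements of Theorem 3 hold for it, for some constant $c$, with $N$ denoting its dimension. This property is preserved by polynomial changes of the dimension, by taking fixed powers of the optimal value, and by losing a factor polylogarithmic in $N$. In each case it suffices to increase $c$ by one.

### 4.1 Sparse Principal Component Analysis

Given $B\in\mathbb R^{N\times N}$, let $\Sigma:=BB^T$. Up to scaling, this is the empirical covariance of the centered data set formed by the columns of $B$ and their negatives.

Fix any one of four problems: (P), or (P$_0$) with $k=\gamma^2$, each with or without the additional constraint $x\ge0$. Let $v_\gamma$ be its optimal value. The following comparison is essentially folklore.

**Proposition 2.** *With $\gamma$ ranging over $1,\dots,N$,*

$$\frac{\|B\|_{2\to4}^2}{8\sqrt{1+\ln N}}\ \le\ \max_\gamma\frac{v_\gamma}\gamma\ \le\ \|B\|_{2\to4}^2 .$$

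*Proof.* By duality and Hölder's inequality, every $x$ satisfies

$$x^T\Sigma x=\|B^Tx\|_2^2\le\|B\|_{2\to4}^2\,\|x\|_{4/3}^2\le\|B\|_{2\to4}^2\,\|x\|_1\|x\|_2 .\tag{6}$$

The feasible points of all four problems have $\|x\|_1\|x\|_2\le\gamma$. This proves the upper bound.

For the lower bound, let $\lambda_k$ be the optimal value of (P$_0$). Choose a unit vector $y$ with $\|By\|_4=\|B\|_{2\to4}$, and let $z_1\ge\dots\ge z_N$ be the absolute values of the entries of $By$. Keeping the $k$ largest of these entries and normalizing gives a feasible point of (P$_0$). This shows that $\lambda_k\ge z_1^2+\dots+z_k^2\ge kz_k^2$. Thus

$$\|B\|_{2\to4}^4=\sum_kz_k^4\le\sum_k\frac{\lambda_k^2}{k^2}\le(1+\ln N)\max_k\frac{\lambda_k^2}k .$$

Now fix $k$ and put $\gamma:=\lceil\sqrt k\rceil\le2\sqrt k$. The positive and negative parts of a maximizer of (P$_0$) are feasible for all four problems. By the triangle inequality, one of them has objective value at least $\lambda_k/4$. Hence $v_\gamma/\gamma\ge\lambda_k/(8\sqrt k)$. ∎

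**Theorem 4.** *Problems (P) and (P$_0$), with or without the constraint $x\ge0$, are almost-polynomially hard. In particular, for some constant $c$, polynomial-time approximation within $N^{1/(\log\log N)^c}$ is impossible under ETH, and within $N^{o(1)}$ is impossible under Gap-ETH. This remains true for algorithms whose output may violate the bound on $\|x\|_1$ or $\|x\|_0$ by the same factor.*

*Proof.* Suppose that we can approximate $v_\gamma$ within $g$. Running the algorithm for $\gamma=1,\dots,N$ and using Proposition 2 approximates $\|B\|_{2\to4}^2$ within $8g\sqrt{1+\ln N}$. Theorem 3 now applies.

For the last claim, suppose that the output has $\|x\|_2\le1$ and $x^T\Sigma x\ge v_\gamma/g$, with $\|x\|_1\le g\gamma$ or $\|x\|_0\le g\gamma^2$. In both cases $\|x\|_1\le g\gamma$. By (6), the number $x^T\Sigma x/(g\gamma)$ lies between $v_\gamma/(g^2\gamma)$ and $\|B\|_{2\to4}^2$. The same argument then applies with $g^2$ in place of $g$. ∎

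Problem (P) has the same optimal value as a quadratic problem in $2N$ nonnegative variables with one ball constraint and one further linear inequality [23, Appendix]. Theorem 4 therefore applies to norm constrained quadratic problems even with this very simple feasible set.

### 4.2 Cubic trust-region subproblems, tensors and separable states

The TRS can be solved to global optimality in polynomial time, to any prescribed accuracy. Raising the degree of its objective by one changes the situation completely.

**Corollary 1.** *The following problems are almost-polynomially hard:*

1. *maximizing a homogeneous cubic polynomial over the unit ball;*
2. *computing the spectral norm of a real third-order tensor;*
3. *maximizing $(y\otimes y')^*M(y\otimes y')$ over real or complex unit vectors $y,y'$, where $M$ is positive semidefinite (the best separable state problem).*

*Proof.* We use the standard identities of [3, 12]. Let $b_i^T$ be the rows of $B$.

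For (1), the maximum of $\sum_iz_i(b_i^Ty)^2$ over $\|y\|_2^2+\|z\|_2^2\le1$ is $\frac2{3\sqrt3}\|B\|_{2\to4}^2$. For (2), the tensor $\sum_ie_i\otimes b_i\otimes b_i$ has spectral norm $\|B\|_{2\to4}^2$. For (3), the matrix $M:=\sum_ib_ib_i^T\otimes b_ib_i^T$ has optimal value $\|B\|_{2\to4}^4$.

Each identity follows from the Cauchy–Schwarz inequality. In the complex case we also use

$$\|By\|_4^2\le\|B\operatorname{Re}y\|_4^2+\|B\operatorname{Im}y\|_4^2\le\|B\|_{2\to4}^2\|y\|_2^2 .$$

Theorem 3 completes the proof. ∎

## 5 Conclusion

We determined the best constant of a weighted hypercontractive inequality up to lower order terms, and used it to encode 3-SAT in the $2\to4$ norm with an exponentially large gap. Under Gap-ETH, it follows that no polynomial-time method for Sparse PCA has a subpolynomial worst-case guarantee, whether it seeks critical points, rounds a relaxation or works in any other way. Two questions remain open. Our results do not exclude a factor $N^{\epsilon}$ for any fixed $\epsilon>0$, so the optimality of the exponent $1/3$ in [7] is undecided. They also rely on exponential-time hypotheses, and we do not obtain NP-hardness.

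## Appendix

We prove Lemma 5. The reduction of the support one coordinate at a time is a standard derandomization technique; see [15].

*One variable.* For any $r+1$ distinct nodes, the integrals of the Lagrange basis polynomials against $\mu$ are the weights of a rule that is exact up to degree $r$. These weights are rational when the nodes are rational.

Let $\mathrm{He}_j$ be the monic Hermite polynomials, and take as nodes the roots $\xi_0,\dots,\xi_r$ of $\mathrm{He}_{r+1}$. The weights are then the Gauss–Hermite weights

$$\frac{r!}{(r+1)\,\mathrm{He}_r(\xi_j)^2}>0 .$$

The polynomial $\mathrm{He}_{r+1}$ has simple real roots and integer coefficients of $r^{O(1)}$ bits. Its roots are therefore bounded by $2^{r^{O(1)}}$ and separated by at least $2^{-r^{O(1)}}$, and the weights are at least $2^{-r^{O(1)}}$.

While the nodes remain within a quarter of this separation from the roots, the Lagrange formula bounds the derivatives of the weights with respect to the nodes by $2^{r^{O(1)}}$. Rounding the roots to $r^{O(1)}$ bits, which takes polynomial time, thus gives a rational rule with positive weights that is exact up to degree $r$.

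*Several variables.* Suppose that we have a rule in $i-1$ variables, with at most $K$ nodes, that is exact up to degree $r$. Its product with the one-variable rule is exact up to degree $r$ in $i$ variables and has at most $(r+1)K$ nodes.

Keep these nodes, and regard exactness as a system of $\binom{i+r}r\le K$ linear equations in nonnegative weights. The system is feasible, so linear programming finds a basic feasible solution, which has at most $K$ nonzero weights. Discard the other nodes and continue until $i=n$.

The coefficients of each system are monomials of degree at most $r$ in the one-variable nodes, and its right-hand sides are Gaussian moments. Their bit lengths are polynomial in $r$ and do not depend on the earlier weights. Since $n,r\le K$, the total time is $K^{O(1)}$. ∎

## References

1. Aaronson, S., Beigi, S., Drucker, A., Fefferman, B., Shor, P.: The power of unentanglement. Theory Comput. 5 (2009)
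2. Adachi, S., Iwata, S., Nakatsukasa, Y., Takeda, A.: Solving the trust-region subproblem by a generalized eigenvalue problem. SIAM J. Optim. 27 (2017)
3. Barak, B., Brandão, F., Harrow, A., Kelner, J., Steurer, D., Zhou, Y.: Hypercontractivity, sum-of-squares proofs, and their applications. STOC (2012)
4. Ben-Sasson, E., Sudan, M.: Short PCPs with polylog query complexity. SIAM J. Comput. 38 (2008)
5. Bakry, D., Gentil, I., Ledoux, M.: Analysis and Geometry of Markov Diffusion Operators. Springer (2014). Background for Section 2.
6. Carlen, E.: Superadditivity of Fisher's information and logarithmic Sobolev inequalities. J. Funct. Anal. 101 (1991)
7. Chan, S.O., Papailiopoulos, D., Rubinstein, A.: On the approximability of sparse PCA. COLT (2016)
8. Dinur, I.: The PCP theorem by gap amplification. J. ACM 54 (2007)
9. Dinur, I.: Mildly exponential reduction from gap 3SAT to polynomial-gap label-cover. ECCC TR16-128 (2016)
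10. Eldan, R., Lehec, J., Shenfeld, Y.: Stability of the logarithmic Sobolev inequality via the Föllmer process. Ann. Inst. H. Poincaré Probab. Statist. 56 (2020)
11. Gross, L.: Logarithmic Sobolev inequalities. Amer. J. Math. 97 (1975)
12. Harrow, A., Montanaro, A.: Testing product states, quantum Merlin–Arthur games and tensor optimization. J. ACM 60 (2013)
13. Impagliazzo, R., Paturi, R., Zane, F.: Which problems have strongly exponential complexity? J. Comput. Syst. Sci. 63 (2001)
14. Jolliffe, I., Trendafilov, N., Uddin, M.: A modified principal component technique based on the LASSO. J. Comput. Graph. Statist. 12 (2003)
15. Karloff, H., Mansour, Y.: On construction of $k$-wise independent random variables. Combinatorica 17 (1997)
16. Ledoux, M.: The Concentration of Measure Phenomenon. AMS (2001)
17. Lehec, J.: Representation formula for the entropy and functional inequalities. Ann. Inst. H. Poincaré Probab. Statist. 49 (2013)
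18. Magdon-Ismail, M.: NP-hardness and inapproximability of sparse PCA. Inf. Process. Lett. 126 (2017)
19. Manurangsi, P.: Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. STOC (2017)
20. Manurangsi, P., Raghavendra, P.: A birthday repetition theorem and complexity of approximating dense CSPs. ICALP (2017)
21. Nelson, E.: The free Markoff field. J. Funct. Anal. 12 (1973)
22. Papadimitriou, C., Yannakakis, M.: Optimization, approximation, and complexity classes. J. Comput. Syst. Sci. 43 (1991)
23. Rontsis, N., Goulart, P.J., Nakatsukasa, Y.: An active-set algorithm for norm constrained quadratic problems. Math. Program. 193 (2022); arXiv:1906.04022
24. Tchakaloff, V.: Formules de cubatures mécaniques à coefficients non négatifs. Bull. Sci. Math. 81 (1957)
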